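\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cin}{\mathcal{C}_{\mathrm{in}}}
\newcommand{\cout}{\mathcal{C}_{\mathrm{out}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\RS}{\mathrm{RS}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\jet}{jet}
\DeclareMathOperator{\lm}{lm}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator*{\E}{\mathbb{E}}

\title{Linear Codes on the Gilbert--Varshamov Bound\\ at Every Rate, from Sublinear Randomness}
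\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random binary linear code of rate $R$ has relative distance close to $h_2^{-1}(1-R)$, the \emph{Gilbert--Varshamov} (GV) bound. The known efficient ways to sample such a code use a number of random bits that is linear in the block length $N$, and the union bound behind them cannot work with fewer.

We show that fewer bits suffice. For every rate $R$ and every relative distance $\delta$ below the GV bound, a binary linear code with these parameters can be sampled in polynomial time from $N^{\kappa}$ random bits, where $\kappa<1$. Any $\kappa>h_2(\delta)/(1-R)$ works. Such a code can also be constructed deterministically in time $2^{O(N^\kappa)}$, where the best previous bound was $2^{O(N/\sqrt{\log N})}$. Our codes are concatenated codes with an explicit outer code, the folded Reed--Solomon code, and a \emph{single} inner code.
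\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{binary linear code} of length $N$ is a subspace $\cC\subseteq\F_2^N$. Its \emph{rate} is $R=\dim(\cC)/N$, and its \emph{relative distance} $\delta$ is the smallest fraction of ones in a nonzero codeword. We would like both to be large. The best asymptotic trade-off known to be achievable is still the one found by Gilbert and Varshamov \cite{Gil52,Var57}: codes exist whenever
\[
R<1-h_2(\delta),
\]
where $h_2$ is the binary entropy function. A random linear code attains this \emph{GV bound} with high probability. Removing the randomness is one of the oldest problems in coding theory.

\paragraph{Random Bits, and Our Question.}
One way to measure progress is to count the random bits that a polynomial-time construction needs. A random generator matrix takes $\Theta(N^2)$ bits. Toeplitz matrices and the Wozencraft ensemble \cite{Mas63} take $\Theta(N)$, and there the count has stood since the 1960s.

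There is a reason for this. These constructions are analyzed by showing that a fixed word causes trouble with probability $2^{-\Omega(N)}$, and then taking a union bound. With $o(N)$ random bits, no event of positive probability is that unlikely. Doron, Mosheiff and Wootters \cite{DMW24} (see also \cite{MRSY24}) point out this obstacle and record that no construction gets past it.

As a possible way around, they propose \emph{concatenation}. Here a message is first encoded by an outer code $\cout$ over a large alphabet, and each resulting symbol is then encoded by a binary inner code $\cin$. Thommesen \cite{Tho83} showed that this reaches the GV bound if every position gets its own independent inner code, which again costs $\Omega(N)$ bits. Reusing one inner code everywhere would save randomness. It is shown in \cite{DMW24} that one inner code suffices at low rates when $\cout$ is random, and finding a suitable explicit $\cout$ is left open.

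\begin{question}\label{q:main}
Can binary linear codes on the GV bound be sampled efficiently from $o(N)$ random bits? Can this be done by concatenating an explicit outer code with a single inner code?
\end{question}

We answer both parts affirmatively, at every rate and with no constant-factor loss.

\paragraph{Our Contributions.}
Our basic construction is short. Take a Reed--Solomon code over $\F_{2^r}$ of length $n\approx 2^r$. Split its coordinates into $M\ll n$ groups, multiply all the coordinates of a group by the same random nonzero field element, and write every symbol in binary. We prove the following.

\begin{enumerate}
\item \textbf{Sublinear randomness.}
\begin{theorem}[Informal; Theorem~\ref{thm:gv}]\label{thm:intro}
Fix $R,\kappa\in(0,1)$ and $\delta\in(0,1/2)$ with $h_2(\delta)<\kappa(1-R)$. There is a polynomial-time algorithm that uses $N^\kappa$ random bits and outputs a binary linear code of length $N$ and rate at least $R$. With probability $1-\exp(-N^{\kappa-o(1)})$, this code has relative distance at least $\delta$.
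\end{theorem}
Every point strictly below the GV curve admits some $\kappa<1$. The gap to the curve may also tend to zero: for any constant $A$, we get $h_2(\delta)\ge 1-R-O(\log\log N/\log N)$ from $N/\log^A N$ bits.

\item \textbf{A deterministic construction in time $2^{N^{1-\Omega(1)}}$.} Our proof produces certificates of minimum distance. As a result, a code with the parameters of Theorem~\ref{thm:intro} can be found deterministically in time $2^{O(N^\kappa)}$.

\item \textbf{An explicit outer code and a single inner code.} Bundle together one coordinate from each group. Every bundle is then encoded by the same linear map, so our code is a concatenated code with one inner code.
\begin{theorem}[Informal; Theorem~\ref{thm:concat}]
At every rate, a folded Reed--Solomon code concatenated with a single inner code, described by $N^{1-\Omega(1)}$ random bits, comes arbitrarily close to the GV bound with high probability. The inner rate may be anywhere in the range that Thommesen's theorem allows for independent inner codes.
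\end{theorem}
\end{enumerate}

\begin{remark}[What remains open]
We do not obtain a deterministic polynomial-time construction, and our exponent $\kappa$ tends to $1$ as the gap to the GV bound tends to $0$. Also, our inner code has length $N^{\kappa+o(1)}$ and is drawn from a structured family. It is not the uniformly random linear code of \cite{DMW24}, and we do not use the sufficient conditions given there.
\end{remark}

\subsection{Related Work}

\paragraph{Low-Randomness Constructions.}
It is classical that a Reed--Solomon code with an independent multiplier in each coordinate, written in binary, lies on the GV bound (see, e.g., \cite{Ret91}). This is the case $M=n$ of our construction. Maeda and Kondo \cite{MK26} obtain distance $\frac12-O(\eps)$ at rate $\Omega(\eps^2)$ with one inner code, from algebraic-geometry outer codes with random coordinate scalings, using $O(\eps N)$ random bits. The works \cite{GM22,MRSY24} save randomness for stronger properties, such as list-decodability. At a fixed rate, all of these use $\Omega(N)$ bits.

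\paragraph{Deterministic Constructions.}
Porat and Rothschild \cite{PR11} reach the GV bound in time exponential in the dimension. Yuan and Zhu \cite{YZ26} recently gave an algorithm that runs in time $2^{O(N/\sqrt{\log N})}$ and polynomial space, using a subexponential algorithm for contracting tensor networks. Their codes are better than ours in lower-order terms, and even exceed the GV count by a factor $\Theta(N)$. Our algorithm is faster than theirs already for a gap of $O(\log\log N/\log N)$. In polynomial time, Ta-Shma \cite{TS17} achieves distance $\frac12-\eps$ at rate $\eps^{2+o(1)}$; see also \cite{CC26,HMZ26}. These codes are not known to meet the GV curve at any fixed rate.

\paragraph{Interpolation with Hidden Derivatives.}
Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ26} introduced the idea of interpolating a differential equation for the message polynomial $f$ even though the received word says nothing about the derivatives of $f$. This led to list decoding of Reed--Solomon codes over prime fields up to capacity \cite{BCPZZ26,Jer26}; see also \cite{HKS26}. Our interpolation step is a form of their method, with multiplicities chosen in the manner of Guruswami--Sudan and Koetter--Vardy \cite{GS99,KV03}.

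In large characteristic, one differential equation leaves few solutions. A binary linear code forces us into characteristic two, where even $f'=0$ has exponentially many. Nor can we hope for a theorem about arbitrary lists of symbols: a full-length Reed--Solomon code of rate $R$ over $\F_{p^2}$ has roughly $p^{R^2p^2}$ codewords with all symbols in $\F_p$. What is new here is a way to keep producing further equations until they become contradictory. It uses the few random multipliers through a leave-one-out argument, similar in spirit to stability arguments in learning theory \cite{BE02}.

\subsection{Technical Overview}

It is convenient to replace Hamming weight by a \emph{cost} $c(y)$ for each field element $y$, satisfying Kraft's inequality. One should think of $2^{-c(y)}$ as the probability that noise of rate $\delta$ produces the bits of $y$. For a Reed--Solomon code of length $n$ and dimension $k$ over $\F_q$, the GV bound amounts to saying that every nonzero codeword has total cost at least about $(n-k)\log q$. We show that $M$ multipliers give about $(n-k)\log M$.

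\paragraph{Section~\ref{sec:potential}: A potential with a short range.}
We never count the cheap codewords. Instead we collect differential equations that they satisfy. We measure a system of equations by a potential $Z$, a weighted count of the monomials in $f$ and its derivatives that the system does not eliminate. The weights depend on a parameter $\tau$, slightly smaller than $M$. The potential has three useful properties. It lies between $1$ and $2^{4\tau}$, unless the system is contradictory. An average surviving monomial has degree at most about $\tau\log\tau$. Finally, at any evaluation point $a$, fixing $f(a)$ to an average value leaves at most about a $1/\tau$ share of $Z$.

\paragraph{Section~\ref{sec:main}: A few multipliers work well.}
Consider the codewords of cost at most $t$, and let $t$ grow in steps large enough to absorb a change in one multiplier. Since $\log Z$ has a short range, some step barely changes $Z$. At that step, the equations that we could have found without looking at a given multiplier are nearly as strong as all of our equations. That multiplier is independent of them, so at each point of its group the cheap symbols get an average share of $Z$. This is a statement about one point at a time, which is why sharing multipliers does no harm.

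Interpolation then adds up the contributions of all $n$ points. We can afford a new equation $Q$, built from surviving monomials, that vanishes to order about $\tau(\log\tau-c(y))$ wherever the codeword has symbol $y$. Substituting $f$ into $Q$ gives a polynomial of degree about $k\tau\log\tau$. So $f$ satisfies $Q$ once its cost is below about $(n-k)\log\tau$. Thus there is always a new equation to add, and the process can only end in a contradiction. The symbol $0$ is unaffected by multipliers, and we treat it separately, by dividing $f$ by $X-a$.

\paragraph{Sections~\ref{sec:gv} and~\ref{sec:concat}: Back to Hamming weight.}
Suitable choices of the cost function give the GV bound and its concatenated form.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
We write $\log$ for the base-two logarithm, $[m]=\{1,\dots,m\}$, and $u_+=\max\{u,0\}$. For $v\in\F_2^m$ we let $\wt(v)$ be its Hamming weight and put $P_\delta(v)=\delta^{\wt(v)}(1-\delta)^{m-\wt(v)}$. For $0<\delta\le 1/2$,
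\begin{equation}\label{eq:ball}
\wt(v)\le\delta m\quad\Longrightarrow\quad \log(1/P_\delta(v))\le m\,h_2(\delta).
\end{equation}

\paragraph{Our Ensemble.}
Let $\F=\F_q$, and let $E\subseteq\F$ be a set of $n$ evaluation points. Fix any partition of $E$ into $M$ groups of size at most $\lceil n/M\rceil$. A \emph{seed} is a vector $\lambda\in(\F^*)^M$, with one entry per group. For $a\in E$, we write $\lambda_a$ for the entry of the group containing $a$. The code with seed $\lambda$ is
\[
\RS_\lambda=\{(\lambda_a f(a))_{a\in E} : f\in\F[X],\ \deg f<k\}.
\]

\begin{definition}[Cost function]
Let $\Gamma$ be a positive integer. A \emph{cost function} is a map $c\colon\F\to\{0,1,\dots,\Gamma\}$ with $\sum_{y\ne0}2^{-c(y)}\le1$. We write $\cost_\lambda(f)=\sum_{a\in E}c(\lambda_af(a))$.
\end{definition}

\paragraph{Differential Polynomials.}
The \emph{Hasse derivatives} of $f\in\F[X]$ are defined by $f(X+T)=\sum_j f^{[j]}(X)T^j$. Let $\jet_af=(f^{[0]}(a),f^{[1]}(a),\dots)$. We use variables $Y=(Y_0,Y_1,\dots)$, and a \emph{monomial} always means a monomial $\mu=\prod_jY_j^{e_j}$ in these variables alone. Let $\K=\F(X)$. For $Q\in\K[Y]$, we write $Q[f]\in\K$ for the result of substituting $f^{[j]}$ for each $Y_j$.

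For an integer $\theta\ge1$, the \emph{$\theta$-level} of $\mu$ is
\[
|\mu|_\theta=\sum_j(j+\theta)e_j,\qquad\text{so that}\qquad|\mu|_{\theta+1}=|\mu|_\theta+\deg\mu.
\]
Let $\cP_\theta(W)$ and $\cP^{\K}_\theta(W)$ be the spans, over $\F$ and over $\K$, of the monomials of $\theta$-level at most $W$. Order the monomials by $\theta$-level, breaking ties lexicographically. This order respects multiplication. We write $\lm_\theta(Q)$ for the largest monomial of a nonzero $Q\in\K[Y]$.

For $Q\in\F[X][Y]$ and $a\in\F$, substitute $X\mapsto a+T$ and $Y_j\mapsto\sum_{l\ge0}\binom{j+l}{j}Y_{j+l}T^l$ in $Q$, and let $Q_{a,i}\in\F[Y]$ be the coefficient of $T^i$. The map $Q\mapsto Q_{a,i}$ is $\F$-linear. Since $f^{[j]}(a+T)=\sum_l\binom{j+l}{j}f^{[j+l]}(a)T^l$, we have
\begin{equation}\label{eq:taylor}
Q[f](a+T)=\sum_{i\ge0}Q_{a,i}(\jet_af)\,T^i.
\end{equation}
Raising an index by $l$ in this substitution comes with a factor $T^l$, so
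\begin{equation}\label{eq:shift}
Q\in\cP^{\K}_\theta(W)\quad\Longrightarrow\quad Q_{a,i}\in\cP_\theta(W+i).
\end{equation}

\paragraph{Counting Monomials.}
For $v>0$ we have
\[
\ln\sum_\mu e^{-v|\mu|_1}=\sum_{j\ge1}\ln\frac1{1-e^{-vj}}=\sum_{m\ge1}\frac1{m(e^{vm}-1)}\le\frac{\pi^2}{6v}.
\]
Let $\tau>0$ and $x=2^{-1/\tau}$. Take $e^{-v}=x$ and then $e^{-v}=\sqrt x$. As $\pi^2/(6\ln^22)<3.5$, we get for all $\theta\ge1$ that
\begin{equation}\label{eq:count}
\sum_\mu x^{|\mu|_\theta}\le2^{4\tau}\qquad\text{and}\qquad\dim\cP_\theta(W)\le2^{7\tau}x^{-W/2}.
\end{equation}

\paragraph{Specialization and Concentration.}
We need two standard facts. For a $\K$-subspace $V\subseteq\K^m$ and $a\in\F$, let $V|_a=\{v(a):v\in V\cap\F[X]^m\}$.

\begin{lemma}\label{lem:spec}
We have $\dim_\F V|_a=\dim_\K V$. A basis of $V|_a$ can be computed in polynomial time from vectors in $\F[X]^m$ that span $V$.
\end{lemma}
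\begin{proof}
Polynomial vectors with independent values at $a$ are independent over $\K$, so $\dim V|_a\le\dim V$. Conversely, select a basis $v_1,v_2,\dots$ of $V$ from the spanning vectors. Suppose that $\sum_iu_iv_i(a)=0$ is a nontrivial relation over $\F$. Among the $v_i$ with $u_i\neq0$, replace one of largest degree by $\sum_iu_iv_i/(X-a)$. The result is a polynomial basis of $V$ with a smaller sum of degrees. After polynomially many such steps, the values at $a$ are independent.
\end{proof}

\begin{lemma}\label{lem:conc}
Let $F$ be a function of $M$ independent random variables, such that changing one variable changes $F$ by at most $\Lambda$. If $\Pr[F\ge t]\ge1/2$ and $u\ge0$, then $\Pr[F\le t-u]\le2e^{-u^2/(M\Lambda^2)}$.
\end{lemma}
\begin{proof}
McDiarmid's inequality \cite{McD89} says that for $v\ge0$, each of the events $F\ge\E F+v$ and $F\le\E F-v$ has probability at most $e^{-2v^2/(M\Lambda^2)}$. Apply it with $v_1=(t-\E F)_+$ and $v_2=(\E F-t+u)_+$. Since $v_1+v_2\ge u$, we get $\Pr[F\ge t]\cdot\Pr[F\le t-u]\le e^{-u^2/(M\Lambda^2)}$.
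\end{proof}

\section{A Useful Potential Function}\label{sec:potential}

Throughout this section, $\tau$ is a power of two with $2\le\tau\le q$, and
\begin{equation}\label{eq:params}
x=2^{-1/\tau},\qquad L=\log\tau+3,\qquad W_0=20\tau^2,\qquad W_1=W_0+\tau L.
\end{equation}

\begin{definition}
A \emph{system} is a finite set $\cG$ of nonzero elements of $\F[X][Y]$. A polynomial $f$ \emph{solves} $\cG$ if $Q[f]=0$ for all $Q\in\cG$. The system is \emph{contradictory} if it contains an element of $\F[X]$.

Let $S_\eta(\cG)$ be the set of monomials that are not divisible by $\lm_\eta(Q)$ for any $Q\in\cG$. For $\theta\in[L+1]$, define
\[
Z_\theta(\cG)=\max_{\eta\in[L+1]}\ \sum_{\mu\in S_\eta(\cG)}x^{|\mu|_\theta}.
\]
\end{definition}

Adding equations to $\cG$ cannot increase $Z_\theta(\cG)$. A contradictory system has no solutions, and its potential is $0$. For any other system, every $S_\eta(\cG)$ contains the monomial $1$, so \eqref{eq:count} gives
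\begin{equation}\label{eq:range}
1\le Z_\theta(\cG)\le2^{4\tau}.
\end{equation}

Our first lemma bounds the average degree of a surviving monomial. Its last inequality will pay for the zeros of a codeword, and it is the only reason that we allow several values of $\theta$.

\begin{lemma}\label{lem:degree}
Suppose that $\cG$ is not contradictory, and write $Z_\theta=Z_\theta(\cG)$. There are $\theta\in[L]$, $\eta\in[L+1]$ and a real number $d\in[0,L]$ such that
\[
\sum_{\mu\in S_\eta(\cG)}x^{|\mu|_\theta}=Z_\theta,\qquad
\sum_{\mu\in S_\eta(\cG)}\deg(\mu)\,x^{|\mu|_\theta}=\tau d\,Z_\theta,\qquad
Z_{\theta+1}\le2^{1-d}Z_\theta.
\]
\end{lemma}
\begin{proof}
For each $\theta\in[L+1]$, let $S^{(\theta)}$ be a set $S_\eta(\cG)$ that attains the maximum defining $Z_\theta$. Draw $\mu\in S^{(\theta)}$ with probability $x^{|\mu|_\theta}/Z_\theta$, and let $d_\theta=\E[\deg\mu]/\tau$.

The set $S^{(\theta)}$ is closed under taking divisors. So, given the other exponents, $e_j$ is a geometric variable of ratio $x^{j+\theta}\le x^{j+1}$, restricted to an initial segment of the nonnegative integers. Its mean is therefore at most $1/(2^{(j+1)/\tau}-1)$. Summing over $j$,
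\[
\tau d_\theta\le\sum_{i=1}^{\tau}\frac{\tau}{i\ln2}+\int_\tau^\infty\frac{du}{2^{u/\tau}-1}\le\frac{\tau(1+\ln\tau)}{\ln2}+\tau\le\tau L.
\]
Thus $d_1,\dots,d_{L+1}$ all lie in $[0,L]$, and some $\theta\in[L]$ has $d_{\theta+1}\ge d_\theta-1$. By Jensen's inequality,
\[
Z_\theta\ge\sum_{\mu\in S^{(\theta+1)}}x^{|\mu|_{\theta+1}}\,2^{\deg(\mu)/\tau}\ge2^{d_{\theta+1}}Z_{\theta+1}\ge2^{d_\theta-1}Z_{\theta+1}.
\]
Take $d=d_\theta$, and take $\eta$ with $S_\eta(\cG)=S^{(\theta)}$.
\end{proof}

Next we ask what a system says about $\jet_af$ once the value $f(a)$ is known. For a subspace $U\subseteq\cP_\theta(W_1)$ and $W\le W_1$, let $H_U(W)$ be the codimension of $U\cap\cP_\theta(W)$ in $\cP_\theta(W)$. Put
\[
\zeta(U)=(1-x)\sum_{W=0}^{W_1}H_U(W)\,x^W.
\]
(The value of $\theta$ will always be clear from context.)

\begin{lemma}\label{lem:local}
For every system $\cG$, point $a\in\F$ and $\theta\in[L]$, there are subspaces $U_y=U_y(\cG,a,\theta)\subseteq\cP_\theta(W_1)$, one for each $y\in\F$, with the following properties.
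\begin{enumerate}
\item\label{it:sound} If $f$ solves $\cG$ and $f(a)=y$, then every element of $U_y$ vanishes at $\jet_af$.
\item\label{it:nonzero} $\displaystyle\frac1{q-1}\sum_{y\ne0}\zeta(U_y)\le\frac{4L}{\tau}\,Z_\theta(\cG)$.
\item\label{it:zero} $\zeta(U_0)\le Z_{\theta+1}(\cG)$.
\end{enumerate}
These subspaces can be computed in time polynomial in $q$, $2^\tau$ and the size of $\cG$.
\end{lemma}
\begin{proof}
For $\eta\in\{\theta,\theta+1\}$, let $s_\eta(W)$ be the number of monomials in $S_\eta(\cG)$ of $\eta$-level at most $W$. Then
\begin{equation}\label{eq:series}
(1-x)\sum_{W\ge0}s_\eta(W)\,x^W=\sum_{\mu\in S_\eta(\cG)}x^{|\mu|_\eta}\le Z_\eta(\cG).
\end{equation}
Let $V_\eta$ be the $\K$-span of those products $\nu Q$, with $\nu$ a monomial and $Q\in\cG$, that lie in $\cP^{\K}_\eta(W_1+\tau)$. Every solution of $\cG$ satisfies every element of $V_\eta$. Let $W\le W_1+\tau$. Each monomial outside $S_\eta(\cG)$ of $\eta$-level at most $W$ is the leading monomial of such a product, and that product lies in $\cP^{\K}_\eta(W)$. Hence
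\begin{equation}\label{eq:codim}
V_\eta\cap\cP^{\K}_\eta(W)\text{ has codimension at most $s_\eta(W)$ in }\cP^{\K}_\eta(W).
\end{equation}

\emph{Nonzero values.} Let $U=V_\theta|_a$. Its elements vanish at $\jet_af$ for every solution $f$. By \eqref{eq:codim} and Lemma~\ref{lem:spec}, the space $U\cap\cP_\theta(W)$ has codimension at most $s_\theta(W)$ in $\cP_\theta(W)$, for all $W\le W_1+\tau$.

Let $\pi_y$ be the linear map on $\F[Y]$ that sets $Y_0=y$ and then reduces modulo the subspace $\{F|_{Y_0=y}:F\in U\}$. For $y\ne0$, define $U_y=\cP_\theta(W_1)\cap\ker\pi_y$. Property~\ref{it:sound} is immediate, and $H_{U_y}(W)=\dim\pi_y(\cP_\theta(W))$.

Let $I\subseteq\F^*$ have at most $\lceil\tau/L\rceil$ elements, and let $\ell_y(Y_0)$, for $y\in I$, be its Lagrange polynomials. They have degree less than $\tau/L$, so they lie in $\cP_\theta(\tau)$. Let $W\le W_1$. Given any $F_y\in\cP_\theta(W)$ for $y\in I$, the polynomial $F=\sum_{y\in I}\ell_yF_y$ lies in $\cP_\theta(W+\tau)$ and has $\pi_y(F)=\pi_y(F_y)$ for all $y\in I$. So the map $(\pi_y)_{y\in I}$ has rank at least $\sum_{y\in I}H_{U_y}(W)$ on $\cP_\theta(W+\tau)$. This map kills $U$, and therefore
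\[
\sum_{y\in I}H_{U_y}(W)\le s_\theta(W+\tau).
\]
By \eqref{eq:series} and $x^{-\tau}=2$, we get $\sum_{y\in I}\zeta(U_y)\le2Z_\theta(\cG)$. We can cover $\F^*$ by $\lceil(q-1)L/\tau\rceil\le2(q-1)L/\tau$ such sets $I$, which gives Property~\ref{it:nonzero}.

\emph{The value zero.} If $f(a)=0$, write $f=(X-a)g$. Then $f^{[j]}=(X-a)g^{[j]}+g^{[j-1]}$, where $g^{[-1]}=0$. In particular, $\jet_af=(0,\jet_ag)$. Let $\sigma$ be the $\K$-algebra automorphism of $\K[Y]$ given by $Y_j\mapsto(X-a)Y_j+Y_{j-1}$, where $Y_{-1}=0$. Then $(\sigma Q)[g]=Q[f]$. Since $\sigma$ is injective and does not increase levels, it maps each finite-dimensional space $\cP^{\K}_{\theta+1}(W)$ onto itself.

Let $U'=(\sigma V_{\theta+1})|_a$. If $f$ solves $\cG$, then the elements of $U'$ vanish at $\jet_ag$. By \eqref{eq:codim} and Lemma~\ref{lem:spec}, the space $U'\cap\cP_{\theta+1}(W)$ has codimension at most $s_{\theta+1}(W)$ in $\cP_{\theta+1}(W)$, for $W\le W_1$. Define
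\[
U_0=\{F\in\cP_\theta(W_1):F(0,Y_0,Y_1,\dots)\in U'\}.
\]
This satisfies Property~\ref{it:sound}. As $|Y_j|_\theta=|Y_{j-1}|_{\theta+1}$, the map $F\mapsto F(0,Y_0,Y_1,\dots)$ sends $\cP_\theta(W)$ into $\cP_{\theta+1}(W)$. Hence $H_{U_0}(W)\le s_{\theta+1}(W)$, and \eqref{eq:series} gives Property~\ref{it:zero}.

Finally, $W_1+\tau=O(\tau^2)$, so by \eqref{eq:count} all the spaces above have dimension $2^{O(\tau)}$. They are computed by linear algebra and Lemma~\ref{lem:spec}.
\end{proof}

\section{A Few Multipliers Work Well}\label{sec:main}

We now prove our main technical result. It holds over every finite field, for every set $E$, and for every partition into groups as in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:main}
Let $2\le M\le n\le q$ and $1\le k\le n$, and let $c\colon\F_q\to\{0,\dots,\Gamma\}$ be a cost function. Call a seed $\lambda$ \emph{good} if every nonzero $f$ of degree less than $k$ has
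\[
\cost_\lambda(f)>t^\star:=(n-k)\log M-n(\log\Gamma+3\log\log M+40).
\]
A uniformly random seed is good with probability at least $1-2e^{-M/(4\Gamma^2)}$. Moreover, a good seed can be found deterministically in time $q^{O(M)}$.
\end{theorem}

We prove the theorem after describing a procedure that certifies good seeds.

\paragraph{Parameters.}
If $M<8\Gamma$, then $t^\star<0$ and every seed is good. So assume that $M\ge8\Gamma$. Let $\tau\ge2$ be the largest power of two with $\tau(\log\tau+3)\Gamma\le M$, and adopt the notation \eqref{eq:params}. Put
\[
\beta=\lceil2\log L\rceil+10,\qquad J=8\tau L,\qquad\Lambda=\Gamma\lceil n/M\rceil\le2\Gamma n/M,
\]
and define thresholds
\[
t_j=(n-k)L-(\beta+10)n-(J-j)\Lambda\qquad\text{for }0\le j\le J+1.
\]
Since $\tau L\Gamma\le M$, we have $J\Lambda\le16n$ and $L+1\le\log M+2\le2\log M$. The maximality of $\tau$ gives $M<2\tau(L+1)\Gamma$, that is, $L>\log M-(\log\Gamma+\log(L+1)-2)$. Together with $\beta\le2\log L+11$, these yield
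\begin{equation}\label{eq:t0}
t_0\ge(n-k)\log M-n(\log\Gamma+3\log\log M+38)\ge t^\star+n.
\end{equation}

Let $B_j(\lambda)$ be the set of nonzero $f$ with $\deg f<k$ and $\cost_\lambda(f)\le t_j$. Call two seeds \emph{adjacent} if they differ in at most one entry. Changing one entry changes the cost of any $f$ by at most $\Lambda$, so
\begin{equation}\label{eq:nest}
B_j(\lambda)\subseteq B_{j+1}(\lambda')\qquad\text{whenever $\lambda$ and $\lambda'$ are adjacent.}
\end{equation}
For $a\in E$, let $\lambda^{(a)}$ be the seed obtained from $\lambda$ by replacing the entry $\lambda_a$ by $1$.

\paragraph{The Procedure.}
We keep a system $\cG_j(\lambda)$ for \emph{every} seed $\lambda$ and every $0\le j\le J+1$. All of them start out empty. We apply the following two rules, in some fixed order, until neither changes anything.

\begin{description}
\item[Copy.] For $j\le J$ and adjacent seeds $\lambda,\lambda'$, add the elements of $\cG_{j+1}(\lambda')$ to $\cG_j(\lambda)$.

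\item[Interpolate.] Take a seed $\lambda$ and integers $j<J$, $\theta\in[L]$, $\eta\in[L+1]$, $0\le m_0\le\tau L$ and $0\le W\le W_0$. Let $D=km_0+10\tau n$. For $a\in E$ and $y\in\F^*$, let
\begin{align*}
U_{a,0}&=U_0(\cG_j(\lambda),a,\theta),& m_{a,0}&=m_0,\\
U_{a,y}&=U_y(\cG_{j+1}(\lambda^{(a)}),a,\theta),& m_{a,y}&=\tau\cdot(L-\beta-c(\lambda_ay))_+.
\end{align*}
Look for a nonzero polynomial of the form
\begin{equation}\label{eq:shape}
Q=\sum_{\mu\in S_\eta(\cG_j(\lambda)),\ |\mu|_\theta\le W}A_\mu(X)\,\mu,\qquad\deg A_\mu<D-k\deg\mu,
\end{equation}
that satisfies the linear conditions
\begin{equation}\label{eq:cond}
Q_{a,i}\in U_{a,y}\qquad\text{for all }a\in E,\ y\in\F\text{ and }0\le i<m_{a,y}.
\end{equation}
If there is such a $Q$, add one to $\cG_j(\lambda)$.
\end{description}

\begin{claim}\label{cl:sound}
At all times, every $f\in B_j(\lambda)$ solves $\cG_j(\lambda)$.
\end{claim}
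\begin{proof}
The Copy rule preserves this by \eqref{eq:nest}. Suppose that $Q$ is added by the Interpolate rule, and let $f\in B_j(\lambda)$. By induction and \eqref{eq:nest}, $f$ solves $\cG_j(\lambda)$ and every $\cG_{j+1}(\lambda^{(a)})$. By \eqref{eq:cond}, Lemma~\ref{lem:local}(\ref{it:sound}) and \eqref{eq:taylor}, the polynomial $Q[f]$ vanishes to order at least $m_{a,f(a)}$ at each $a\in E$.

Let $z\le k$ be the number of zeros of $f$ in $E$. Using $m_0\le\tau L$ and $\cost_\lambda(f)\le t_J$,
\begin{align*}
\sum_{a\in E}m_{a,f(a)}&\ge zm_0+\tau\big((n-z)L-\beta n-\cost_\lambda(f)\big)\\
&\ge km_0+\tau\big((n-k)L-\beta n-t_J\big)=D.
\end{align*}
On the other hand, \eqref{eq:shape} gives $\deg Q[f]<D$. So $Q[f]=0$.
\end{proof}

\begin{claim}\label{cl:time}
The procedure stops, and it runs in time $q^{O(M)}$.
\end{claim}
\begin{proof}
A successful interpolation removes $\lm_\eta(Q)$ from $S_\eta(\cG_j(\lambda))$, and this monomial lies in $\cP_1(W_0)$. By \eqref{eq:count} and $\tau\le M$, there are at most $Jq^M(L+1)2^{17\tau}=q^{O(M)}$ successful interpolations. Each one produces a polynomial with at most $2^{17\tau}$ monomials and with $X$-degree less than $D\le\poly(q)$. Every effective use of the Copy rule puts one of these polynomials into a system that did not yet contain it. So there are $q^{O(M)}$ steps in all. Finding the next step takes linear algebra on objects of size $q^{O(M)}$, by Lemma~\ref{lem:local}.
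\end{proof}

The heart of the matter is the following claim, whose proof we postpone.

\begin{claim}\label{cl:complete}
When the procedure stops, $\cG_0(\lambda)$ is contradictory for at least half of the seeds $\lambda$.
\end{claim}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\cG_0(\lambda)$ is contradictory, then $B_0(\lambda)$ is empty by Claim~\ref{cl:sound}, and so $\lambda$ is good by \eqref{eq:t0}. By Claims~\ref{cl:time} and~\ref{cl:complete}, the procedure finds such a seed in time $q^{O(M)}$.

Now let $F(\lambda)$ be the least cost of a nonzero $f$ of degree less than $k$. We have just seen that $\Pr[F\ge t_0]\ge1/2$. Changing one entry of $\lambda$ changes $F$ by at most $\Lambda$. By \eqref{eq:t0} and Lemma~\ref{lem:conc} with $u=n$,
\[
\Pr[F\le t^\star]\le2e^{-n^2/(M\Lambda^2)}\le2e^{-M/(4\Gamma^2)}.\qedhere
\]
\end{proof}

It remains to prove Claim~\ref{cl:complete}.

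\begin{proof}[Proof of Claim~\ref{cl:complete}]
From now on, $\cG_j(\lambda)$ denotes the final system. The procedure is deterministic and treats all seeds together, so the whole table of systems is fixed. We then draw $\lambda$ uniformly at random.

\medskip\noindent\textbf{Leaving out one multiplier.}
For $0\le j<J$, $\theta\in[L]$ and $a\in E$, write $\cH=\cG_{j+1}(\lambda^{(a)})$ and define
\[
\rho_{j,\theta,a}=\frac{\tau}{4L\,Z_\theta(\cH)}\sum_{y\ne0}2^{-c(\lambda_ay)}\,\zeta\big(U_y(\cH,a,\theta)\big),
\]
with $\rho_{j,\theta,a}=0$ if $\cH$ is contradictory. The system $\cH$ is determined by the other $M-1$ entries of $\lambda$. Given those entries, $\lambda_ay$ is uniform in $\F^*$, so $2^{-c(\lambda_ay)}$ has expectation at most $1/(q-1)$. Lemma~\ref{lem:local}(\ref{it:nonzero}) then gives $\E[\rho_{j,\theta,a}]\le1$.

Let $\alpha_j=\frac1{nL}\sum_{\theta,a}\rho_{j,\theta,a}$. By Markov's inequality, at least half of the seeds satisfy
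\begin{equation}\label{eq:markov}
\sum_{j=0}^{J-1}\alpha_j\le2J.
\end{equation}
Fix such a seed $\lambda$, and suppose that $\cG_0(\lambda)$ is not contradictory. We will show that the Interpolate rule can still add a polynomial, which is impossible.

\medskip\noindent\textbf{Choosing the threshold.}
Since the Copy rule changes nothing, for all $j<J$ and $a\in E$ we have
\begin{equation}\label{eq:chain}
\cG_0(\lambda)\supseteq\cG_j(\lambda)\supseteq\cG_{j+1}(\lambda^{(a)})\supseteq\cG_{j+2}(\lambda).
\end{equation}
In particular, none of these systems is contradictory. The numbers
\[
\gamma_j=\sum_{\theta\in[L]}\log\frac{Z_\theta(\cG_{j+2}(\lambda))}{Z_\theta(\cG_j(\lambda))}
\]
are sums of nonnegative terms. Their sum telescopes, and \eqref{eq:range} gives $\sum_{j<J}\gamma_j\le2L\cdot4\tau=J$. Combining this with \eqref{eq:markov}, some $j<J$ has $\alpha_j/2+\gamma_j\le2$. Fix this $j$, so that $\alpha_j\le4$ and $\gamma_j\le2$.

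Apply Lemma~\ref{lem:degree} to $\cG_j(\lambda)$ to obtain $\theta$, $\eta$ and $d$. Write $S=S_\eta(\cG_j(\lambda))$ and $Z=Z_\theta(\cG_j(\lambda))$, and set $m_0=\lceil\tau d\rceil\le\tau L$. This fixes every choice in the Interpolate rule except for $W$.

By \eqref{eq:chain} and $\gamma_j\le2$, we have $Z_\theta(\cG_{j+1}(\lambda^{(a)}))\le4Z$ for every $a$. Also, $\sum_a\rho_{j,\theta,a}\le nL\alpha_j\le4nL$. Hence
\begin{equation}\label{eq:load}
\sum_{a\in E}\sum_{y\ne0}2^{-c(\lambda_ay)}\zeta(U_{a,y})\le\frac{4L}{\tau}\cdot4Z\cdot4nL=\frac{64L^2nZ}{\tau}.
\end{equation}
For the value zero, Lemma~\ref{lem:local}(\ref{it:zero}) and Lemma~\ref{lem:degree} give
\begin{equation}\label{eq:zeroload}
\zeta(U_{a,0})\le2^{1-d}Z.
\end{equation}

\medskip\noindent\textbf{Counting unknowns.}
The polynomials of the form \eqref{eq:shape} make up an $\F$-vector space of dimension
\[
u(W)=\sum_{\mu\in S,\ |\mu|_\theta\le W}(D-k\deg\mu)_+.
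\]
By Lemma~\ref{lem:degree} and $m_0\ge\tau d$,
\[
(1-x)\sum_{W\ge0}u(W)x^W\ge\sum_{\mu\in S}(D-k\deg\mu)\,x^{|\mu|_\theta}=(D-k\tau d)Z\ge10\tau nZ.
\]
We have $u(W)\le D\,2^{7\tau}x^{-W/2}$ by \eqref{eq:count}, and $D\le\tau n(L+10)$. So the terms with $W>W_0$ contribute at most
\[
D\,2^{7\tau}(1+\sqrt x)\,x^{W_0/2}\le\tau n(L+10)\,2^{1-3\tau}\le\tau n\le\tau nZ.
\]
Therefore,
\begin{equation}\label{eq:unknowns}
(1-x)\sum_{W=0}^{W_0}u(W)x^W\ge9\tau nZ.
\end{equation}

\medskip\noindent\textbf{Counting conditions.}
Let $W\le W_0$ and $i<m_{a,y}\le\tau L$. Then $W+i\le W_1$, and $Q_{a,i}\in\cP_\theta(W+i)$ by \eqref{eq:shift}. So the conditions \eqref{eq:cond} have rank at most
\[
v(W)=\sum_{a\in E}\sum_{y\in\F}\sum_{i<m_{a,y}}H_{U_{a,y}}(W+i),
\]
and
\[
(1-x)\sum_{W=0}^{W_0}v(W)x^W\le\sum_{a\in E}\sum_{y\in\F}\zeta(U_{a,y})\sum_{i<m_{a,y}}x^{-i}.
\]
The sum $\sum_{i<m}x^{-i}$ is $0$ if $m=0$, and it is always at most $2^{m/\tau}/(2^{1/\tau}-1)\le\frac32\tau\,2^{m/\tau}$. By \eqref{eq:zeroload}, the terms with $y=0$ contribute at most
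\[
n\cdot2^{1-d}Z\cdot\tfrac32\tau\,2^{d+1}=6\tau nZ.
\]
By \eqref{eq:load} and $2^L=8\tau$, the terms with $y\ne0$ contribute at most
\[
\tfrac32\tau\,2^{L-\beta}\cdot\frac{64L^2nZ}{\tau}=768L^2\,2^{-\beta}\,\tau nZ\le\tau nZ.
\]
Therefore,
\begin{equation}\label{eq:conditions}
(1-x)\sum_{W=0}^{W_0}v(W)x^W\le7\tau nZ.
\end{equation}

\medskip\noindent\textbf{Conclusion.}
By \eqref{eq:unknowns} and \eqref{eq:conditions}, some $W\le W_0$ has $u(W)>v(W)$. For this $W$, there is a nonzero $Q$ satisfying \eqref{eq:shape} and \eqref{eq:cond}. Since $\lm_\eta(Q)\in S$, this $Q$ is not already in $\cG_j(\lambda)$. So the procedure had not stopped, a contradiction.
\end{proof}

\section{Reaching the GV Bound}\label{sec:gv}

We now choose the cost function that corresponds to Hamming weight. Theorem~\ref{thm:intro} follows from the next theorem by taking $b=\lfloor N^\kappa\rfloor$ and rounding $RN$ and $\delta N$ up.

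\begin{theorem}\label{thm:gv}
There is an absolute constant $C$ for which the following holds. Let $N\ge C$ and $2\le b\le N$ be integers. Let $R\in(0,1)$ and $\delta\in(0,1/2]$ be multiples of $1/N$ that satisfy
\begin{equation}\label{eq:gv}
h_2(\delta)\le(1-R)\frac{\log b}{\log N}-C\,\frac{\log\log N}{\log N}.
\end{equation}
Then a generator matrix of a binary linear code of length $N$, rate at least $R$ and relative distance greater than $\delta$ can be produced in either of the following ways:
\begin{enumerate}
\item in time $\poly(N)$ from at most $b$ random bits, with failure probability $\exp(-\Omega(b/\log^5N))$;
\item deterministically, in time $2^{O(b)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $r$ be the least integer with $r2^r\ge N$, so that $\frac12\log N\le r\le\log N$. Set
\[
q=2^r,\qquad n=\lfloor N/r\rfloor,\qquad k=\lceil RN/r\rceil,\qquad M=\lfloor b/(2r)\rfloor.
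\]
The right side of \eqref{eq:gv} is positive, so $b\ge\log^CN$ and $1-R\ge C\log\log N/\log N$. For large $C$, this ensures that $2\le M\le n\le q$ and $k\le n$.

Identify $\F_q$ with $\F_2^r$ by any basis. Let $\cC_\lambda\subseteq\F_2^N$ be $\RS_\lambda$ written in binary and padded with zeros. It is linear, of dimension $kr\ge RN$. Define
\[
c(y)=\lceil\log(1/P_\delta(y))\rceil.
\]
Since $\delta\ge1/N$, this is a cost function with $\Gamma=\lceil r\log N\rceil$. By \eqref{eq:ball}, if the codeword of $f$ has weight at most $\delta N$, then $\cost_\lambda(f)\le Nh_2(\delta)+n$.

On the other hand, we have $n-k\ge(1-R)N/\log N-2$ and $\log M\ge\log b-O(\log\log N)$, while $n\le2N/\log N$. So the threshold of Theorem~\ref{thm:main} satisfies
\[
t^\star\ge(1-R)N\,\frac{\log b}{\log N}-O\!\left(\frac{N\log\log N}{\log N}\right),
\]
with an absolute implied constant. For large $C$, \eqref{eq:gv} now gives $t^\star\ge Nh_2(\delta)+n$. Hence $\cC_\lambda$ has relative distance greater than $\delta$ for every good seed $\lambda$. As $q^{O(M)}=2^{O(b)}$, this proves the second item.

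For the first item, sample each entry of $\lambda$ by reducing a uniform $2r$-bit integer modulo $q-1$ and using the result as an index into $\F_q^*$. This takes at most $b$ bits in total. Each value has probability at most $(q+2)/q^2\le(1+1/q)/(q-1)$. So every seed is at most $(1+1/q)^M\le e$ times as likely as under the uniform distribution. The failure probability is therefore at most $2e\cdot e^{-M/(4\Gamma^2)}=\exp(-\Omega(b/\log^5N))$. Since $q\le N$, both the field and the generator matrix can be built in time $\poly(N)$.
\end{proof}

\begin{remark}[Other fields]
Theorem~\ref{thm:main} makes no assumption on the characteristic. For a fixed prime power $p$, take $q=p^r$ and replace $P_\delta(y)$ by $(\delta/(p-1))^{\wt(y)}(1-\delta)^{r-\wt(y)}$. The same argument then gives $\F_p$-linear codes on the $p$-ary GV bound.
\end{remark}

\begin{remark}[The dual code]
Suppose that $E=\F_q$ and that the basis is self-dual. Then the dual of $\cC_\lambda$ is the code of the same form with dimension parameter $q-k$ and with every multiplier inverted. The inverse of a uniform seed is uniform, so with high probability the code and its dual are both close to the GV bound.
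\end{remark}

\section{An Explicit Outer Code with a Single Inner Code}\label{sec:concat}

Finally, we answer the second part of Question~\ref{q:main}. Fix $\kappa,R_{\rm out}\in(0,1)$ and $R_{\rm in}\in(0,1]$. For a growing integer $r$, let
\[
q=2^r,\quad M=\lceil q^\kappa\rceil,\quad n=M\left\lfloor\frac{q-1}M\right\rfloor,\quad k=\lceil R_{\rm out}n\rceil,\quad n_0=\lfloor r/R_{\rm in}\rfloor,\quad N=nn_0.
\]
Let $\xi$ generate $\F_q^*$. Our outer code $\cout$ is the \emph{folded Reed--Solomon code} \cite{GR08}. It has length $n/M=N^{1-\kappa-o(1)}$ and alphabet $\F_q^M$. For $0\le i<n/M$, the $i$-th symbol of the codeword of a polynomial $f$ of degree less than $k$ is
\[
\big(f(\xi^{iM+1}),f(\xi^{iM+2}),\dots,f(\xi^{iM+M})\big).
\]
Given an injective $\F_2$-linear map $\cC_0\colon\F_q\to\F_2^{n_0}$ and a seed $\lambda$, our inner code is
\[
\cin(y_1,\dots,y_M)=\big(\cC_0(\lambda_1y_1),\dots,\cC_0(\lambda_My_M)\big).
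\]
The seed has $N^{\kappa+o(1)}$ bits. The concatenated code $\cout\circ\cin$ is a binary linear code of length $N$ and rate at least $R:=R_{\rm in}R_{\rm out}$.

\begin{theorem}\label{thm:concat}
Fix a rational $\delta\in(0,1/2)$ such that
\[
R_{\rm in}\ge1+\log(1-\delta)\qquad\text{and}\qquad h_2(\delta)<1-R-(1-\kappa)(R_{\rm in}-R).
\]
There is a map $\cC_0$, computable in time $\poly(N)$, such that $\cout\circ\cin$ has relative distance greater than $\delta$ with probability $1-\exp(-N^{\kappa-o(1)})$ over the choice of $\lambda$.
\end{theorem}

\begin{remark}[The hypotheses]
As $\kappa\to1$, the second hypothesis becomes the GV bound. On the GV curve, the first is the condition on the inner rate in Thommesen's theorem \cite{Tho83}, and it always holds for $R_{\rm in}=1$. In the low-rate regime of \cite{DMW24}, where $\delta=\frac12-\eps$, one may take $R_{\rm in}=3\eps$, $R_{\rm out}=\eps/2$ and $\kappa=1-\eps/3$.
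\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:concat}]
Fix an $\F_2$-linear injection $\iota\colon\F_q\to\F_{2^{n_0}}\cong\F_2^{n_0}$. Consider the maps $\cC_0(y)=w\cdot\iota(y)$ for nonzero $w\in\F_{2^{n_0}}$, and let $\omega=\sum_{y\in\F_q}P_\delta(\cC_0(y))$. For random $w$ and $y\ne0$, the word $\cC_0(y)$ is a uniform nonzero word. By the first hypothesis,
\[
\E_w[\omega]\le(1-\delta)^{n_0}+\frac{2^r-1}{2^{n_0}-1}\le2^{r-n_0+1}.
\]
There are only $\poly(N)$ choices of $w$, so we can find one with $\omega\le2^{r-n_0+1}$ by trying them all.

Let $E=\{\xi^1,\dots,\xi^n\}$, grouped by the exponent modulo $M$. Then $\cout\circ\cin$ is obtained by applying $\cC_0$ to each symbol of $\RS_\lambda$. The function
\[
c(y)=\big\lceil\log\big(\omega/P_\delta(\cC_0(y))\big)\big\rceil
\]
is a cost function with $\Gamma=O(r)$. By \eqref{eq:ball}, a codeword of weight at most $\delta N$ has cost at most
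\[
n(r-n_0+2)+Nh_2(\delta)=N\big(R_{\rm in}-1+h_2(\delta)+o(1)\big).
\]
Meanwhile, the threshold of Theorem~\ref{thm:main} is
\[
t^\star=(1-R_{\rm out})\kappa rn-O(n\log r)=N\big(\kappa(R_{\rm in}-R)-o(1)\big).
\]
By the second hypothesis, $t^\star$ is the larger of the two for large $r$. So every good seed gives relative distance greater than $\delta$. By Theorem~\ref{thm:main}, a seed fails to be good with probability at most $2e^{-M/(4\Gamma^2)}=\exp(-N^{\kappa-o(1)})$.
\end{proof}

\end{document}
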